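\documentclass{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\Br{\mathop{\rm Br}\nolimits}
\def\Spec{\mathop{\rm Spec}\nolimits}
\def\Sper{\mathop{\rm Sper}\nolimits}
\def\dlog{\mathop{\rm dlog}\nolimits}

\title{Milnor's Conjecture on Quadratic Forms\\ over Arbitrary Semilocal Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\maketitle

\begin{abstract}
We prove Milnor's conjecture on quadratic forms for every commutative
semilocal ring $R$. That is, the $n$th graded piece of the Witt group of
quadratic spaces over $R$ is the syntomic cohomology group
$H^n(R,\Z/2(n-1))$. The point is that $2$ need be neither zero nor a unit.
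The ring need not be regular or henselian, and its residue fields may be small.

The main step works for any prime $p$. Let $\rho$ be a primitive $p$th root
of one. Saltman's mixed characteristic Artin-Schreier polynomial describes
cyclic extensions of degree $p$ of $\Z[\rho]$ algebras. We show that over a
semilocal $\Z[\rho]$ algebra the cup products of these extensions with units
generate $H^n(R,\Z/p(n-1))$. It follows that the Merkurjev-Suslin theorem on
generation by cyclic algebras holds for semilocal rings even when the
exponent is not invertible.

In section one we calculate with symbols whose first entry is $1$ modulo
$(\rho-1)^p$. In section two we prove that over a smooth ring these symbols
account for all unramified classes. Section three treats cohomology and
Brauer groups, and section four treats quadratic forms.
\end{abstract}

\section*{Introduction}

Milnor's conjecture \cite{Mi} says that quadratic forms over a field $F$ of
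characteristic not two are governed by Galois cohomology. If $I$ is the ideal
of even dimensional forms in the Witt ring, then
$I^n/I^{n+1} \cong H^n(F,\Z/2)$. The case $n=2$ is due to Merkurjev and the
general case to Voevodsky and Orlov-Vishik-Voevodsky \cite{OVV}. The companion
result about algebras is the Merkurjev-Suslin theorem \cite{MS}. When $F$
contains a primitive $m$th root of one, cyclic algebras generate the $m$
torsion of the Brauer group $\Br(F)$.

Both theorems have counterparts in the excluded characteristic, where an
Artin-Schreier extension takes the place of a Kummer extension. For algebras
this is classical, and for quadratic forms it is a theorem of Kato \cite{Ka}.
Thanks to \cite{BL} there is now one group,
$$H^n_p(R) = H^n(R,\Z/p(n-1)),$$
which is defined for every commutative ring and is the right group for fields
of either kind. The group $H^1_p(R)$ classifies cyclic extensions of degree
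$p$, and for semilocal $R$ the group $H^2_p(R)$ is the $p$ torsion of $\Br(R)$.

The theory of quadratic forms over semilocal rings was built with no
assumption on $2$ (see \cite{Ba}), so one asks whether these theorems hold in
that generality. Hoobler \cite{Ho} extended the Merkurjev-Suslin theorem to
semilocal rings, with $m$ prime to the residue characteristics. Kerz
\cite{Ke1} proved Milnor's conjecture for local rings containing an infinite
field of characteristic not two, and Jacobson \cite{Ja} proved it for all
local rings in which $2$ is a unit. For henselian local rings both questions
reduce to the residue field. To our knowledge both were open for general local
rings of mixed characteristic at the residue characteristic, even for the
local rings of smooth schemes over $\Z$.

We settle both here. Theorem~\ref{thm:milnor} is Milnor's conjecture for every
semilocal ring. Theorem~\ref{thm:symbols} says that $H^n_p(R)$ is generated by
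symbols whenever $R$ is a semilocal algebra over $\Z[\rho]$, where $\rho$ is a
primitive $p$th root of one. Corollary~\ref{cor:ms} is the Merkurjev-Suslin
theorem on cyclic algebras with no assumption that $m$ is invertible.

The difficulty is visible in Hamilton's quaternions. The symbol $\{-1,-1\}$
has unit entries in $\Z_{(2)}$, but it does not come from $\Br(\Z_{(2)})$. So
it is not enough to write a class in terms of symbols of units. Such symbols
belong to the neighboring group $H^n(R,\Z/p(n))$, and they are studied in
mixed characteristic in \cite{Lu}, \cite{LM} and \cite{Bo}. We need one entry
to be $1$ modulo $\eta^p$, where $\eta = \rho-1$, and we have to keep this
congruence through every step.

The idea that makes this possible is taken from Saltman \cite{Sa1}. The
substitution $X = 1+\eta Z$ turns the Kummer equation $X^p = 1+\eta^pa$ into a
polynomial that is separable in all characteristics. Saltman uses it to build
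an algebra whose class is a symbol $\{1 \pm \eta^pst,t\}$ and which stays
Azumaya where $t$ vanishes. Our Lemma~\ref{lem:unit} is the corresponding
fact about symbols of any length, and most of sections one and two rests on
it. The substitution itself is older \cite{SOS}. Symbols of this shape appear
for henselian valued fields in \cite{BK} and for arithmetic surfaces in
\cite{Su}, and they are relatives of the symbols of Dennis and Stein \cite{DS}.

Several other tools are adapted from earlier work. The general position
argument for norms is Gabber's (see \cite{EM}, \cite{Ke1}), and the use of
quadratic and cubic extensions for small residue fields is Kerz's \cite{Ke2}.
The geometry in section two combines Quillen's trick, in the form of
\cite{GiL}, with Lindel's lemma \cite{Li}, much as in \cite{Ce} and \cite{Lu}.
Lemma~\ref{lem:excision} is modeled on the co-Cartesian square of \cite{Ke1}.
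The passage from smooth rings to all rings is Hoobler's \cite{Ho}. We use, and
do not reprove, the theorems over fields. These and the other substantial
results we quote are stated in the appendix as (A1) to (A8).

Let us also say what is not done. When $2$ is not a unit, symmetric bilinear
forms differ from quadratic forms, and we do not compute their graded Witt
ring. We give generators of $H^n_p(R)$ but not a presentation. For odd $p$ we
need the root of one, as the Merkurjev-Suslin theorem does.

\section{The symbols}

All rings are commutative, and semilocal means having finitely many maximal
ideals. Fix a prime $p$ and set $\Lambda = \Z[\rho]$ and $\eta = \rho-1$. We
recall from \cite[section 1]{Sa1} that
$$(1+\eta Z)^p = 1+\eta^p(Z^p+g(Z))$$
for a polynomial $g \in \Lambda[Z]$ congruent to $-Z$ modulo $\eta$. Here
$g(0)=0$ and $g'(0) = p/\eta^{p-1}$ is a unit. If $R$ is a $\Lambda$ algebra
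and $1+\eta^pa \in R^*$, then
$$S_a = R[Z]/(Z^p+g(Z)-a)$$
is a cyclic Galois extension of $R$, a generator acting by
$Z \mapsto \rho Z+1$. After inverting $\eta$ it is the Kummer extension
$X^p = 1+\eta^pa$.

For a field $K$ let $k_n(K)$ be the $n$th Milnor $K$-group modulo $p$. We use
residues, norms, the projection formula and Weil reciprocity as in
\cite[chapter 7]{GS}. An element with zero residue at a discrete valuation has
a well defined value in $k_n$ of the residue field. Recall also that
$\{x,y\}=0$ when $y$ is a norm from $K[X]/(X^p-x)$.

In this section $R$ is a domain containing $\Lambda$, with field of fractions
$K$. For $n \geq 1$ and $0 \neq e \in R$ let $U_n(R,e) \subset k_n(K)$ be the
subgroup generated by the symbols
$$\{1+\eta^pea,b_2,\ldots,b_n\}$$
where $a \in R$ and all $n$ entries are units of $R$. Clearly
$U_n(R,ee') \subset U_n(R,e)$. We write $U_n(R)$ for $U_n(R,1)$.

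Such a symbol does not change if we multiply some $b_i$ by the norm of a unit
of $S_{ea}$. When $R$ is semilocal, this unit can be prescribed independently
modulo each maximal ideal. Note that the norms of units of an \'etale algebra
of rank $p$ over a field $\kappa$ include $\kappa^{*p}$, and are all of
$\kappa^*$ if $\kappa$ is finite. The reason for keeping track of $e$ is that
its divisors may be used as entries.

\begin{lemma}\label{lem:unit} If $R$ is semilocal and $b$ is a unit of
$R[1/e]$, then $\{b\}U_n(R,e) \subset U_{n+1}(R,e)$.
\end{lemma}

\begin{proof} Let $x = 1+\eta^pea$ be a unit and $S = S_{ea}$. It suffices to
find $u \in R^*$ with $\{x,b\} = \{x,u\}$, and we may assume that $b$ is in
$R$ and divides a power of $e$. Now $0$ is a simple root of $Z^p+g(Z)-ea$
modulo $e$, so this polynomial has a root modulo $b$. This gives an $R$
algebra surjection $S \to R/bR$. Since $S/R$ is \'etale, $R/bR$ is thereby a
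direct factor of $S/bS$. Thus the kernel is locally generated by $b$ or by
$1$. As $S$ is semilocal, the kernel is a principal ideal $wS$. Taking Fitting
ideals of the $R$ module $S/wS \cong R/bR$, we have $b = uN(w)$ for a unit
$u$. Finally $\{x,N(w)\}=0$.
\end{proof}

Suppose $x$, $1+x$, $1+y$ and $1-xy$ are nonzero elements of $K$. The elements
$(1+x)/(1-xy)$ and $-x(1+y)/(1-xy)$ have sum $1$. Expanding the resulting
Steinberg relation gives the well known identity
\begin{equation}\label{eq:product}
\{1+x,1+y\} = \{1-xy,\ x(1+y)/(1+x)\}.
\end{equation}
It lets us move a congruence from the second entry to the first.

\begin{lemma}\label{lem:product} Suppose $R$ is semilocal, $e,e' \neq 0$, and
$1+\eta^pea$ and $1+e'a'$ are units. Then
$\{1+\eta^pea,1+e'a'\} \in U_2(R,ee')$.
\end{lemma}

\begin{proof} Set $x = \eta^pea$ and $y = e'a'$. We may assume $x \neq 0$. We
first arrange that $1-xy$ is nonzero modulo each maximal ideal $M$. This is
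automatic if $M$ contains $x$ or $e'$, and also if $R/M = \F_2$, since then
$y \in M$. For any other $M$ there are at least two nonzero norms from
$S_{ea}/MS_{ea}$. So after multiplying $1+y$ by the norm of a suitable unit in
$1+e'S_{ea}$, we have $xy \not\equiv 1$ modulo all these $M$.

Since $\eta^p$ is a $p$th power, (\ref{eq:product}) now says that our symbol
is $\{1-\eta^pee'aa',eau\}$ with $u \in R^*$. This is in $U_2(R,ee'a)$ by
Lemma~\ref{lem:unit}.
\end{proof}

We next show that norms preserve the groups $U_n$. Let $0 \neq P \in K[z]$,
and suppose $\beta \in k_n(K(z))$ has zero residue at the zeros of $P$. Set
$$N_P\beta = \sum_y v_y(P)\,N_{K(y)/K}\,\beta(y) \in k_n(K),$$
where $y$ runs over the closed points of the affine line at which $P$ vanishes.

\begin{lemma}\label{lem:bignorm} Suppose $R$ is semilocal with infinite
residue fields. Let $P \in R[z]$ be monic and comaximal with $F \in R[z]$,
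where $F \neq 0$. Then $N_P$ maps $U_n(R[z][1/F])$ into $U_n(R)$.
\end{lemma}

\begin{proof} Consider tuples $(P;f_1,\ldots,f_n)$ in $R[z]$, where $P$ has
unit leading coefficient and each $f_i$ is a unit modulo $P$. We claim that if
two such tuples are congruent modulo $\eta^p$, and $\deg P = \deg P' = m$, then
$$N_P\{f_1,\ldots,f_n\} - N_{P'}\{f_1',\ldots,f_n'\} \in U_n(R).$$
The lemma is the case where $f_1'=1$ and the tuples otherwise agree.

We induct on $m$, the case $m=0$ being empty. For a polynomial $w_i$ of degree
less than $m$, let $v_i$ and $v_i'$ be the remainders of $f_iw_i$ modulo $P$
and of $f_i'w_i$ modulo $P'$. These are congruent modulo $\eta^p$. Choose
$w_1,\ldots,w_n$ in turn so that $w_i$, $v_i$ and $v_i'$ have a unit as
coefficient of $z^{m-1}$, and are comaximal with $PP'$ and with $w_jv_jv_j'$
for all $j<i$. This is possible because $w_i \mapsto v_i$ and
$w_i \mapsto v_i'$ are linear automorphisms, so that modulo each maximal ideal
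we are imposing finitely many nonempty open conditions on $w_i$.

Replace $f_i$ by $v_i/w_i$ and $f_i'$ by $v_i'/w_i$, and expand. We are
reduced to the case where the $f_i$ are pairwise comaximal of degree $m-1$
with unit leading coefficients, and likewise the $f_i'$. Weil reciprocity for
$\{P,f_1,\ldots,f_n\}$ then gives
$$N_P\{f_1,\ldots,f_n\} =
\sum_i \pm N_{f_i}\{P,f_1,\ldots,\widehat{f_i},\ldots,f_n\} + \gamma,$$
where $\gamma$ comes from the residue at infinity. It is an integer
combination of symbols whose entries are $-1$ and the leading coefficients.
The signs and integers are the same for the primed tuple. By induction,
corresponding terms of the two sums differ by elements of $U_n(R)$. So do
$\gamma$ and $\gamma'$, as their entries are units which are congruent modulo
$\eta^p$.
\end{proof}

With finite residue fields there is no room for such choices. We only need
extensions of small degree, and for these we can use the freedom to multiply
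entries by norms. Suppose $R \subset R'$ are semilocal domains, $R'/R$ is
finite \'etale of rank $d=2$ or $3$, and $R'/MR'$ is a field for every maximal
ideal $M$ of $R$. We call such an extension {\it inert}.

Say a pair $(x,b)$ of units of $R'$ is {\it good} if $1,b,x/b$ and $x,b,x/b$
are both bases of $R'/R$. When $d=2$ we omit $x/b$ from both lists. Suppose
$(x,b)$ is good and $x \in 1+cR'$ for some $c \in R$. In the first basis write
$$x = x_0+\lambda b+\epsilon_2x/b,$$
with $\epsilon_2=0$ if $d=2$. Then $x_0 \in 1+cR$ and
$\lambda,\epsilon_2 \in cR$. Also $x_0$ is a unit, because the second list is
a basis. Set $\epsilon_1 = -\lambda/x_0$, $x_1 = 1-\epsilon_1b$ and
$x_2 = 1-\epsilon_2/b$, so that $xx_2 = x_0x_1$. Both $x_1$ and $x_2$ are
units, since $1$ and $b$ are independent in each field $R'/MR'$. The Steinberg
relations $\{x_1,\epsilon_1b\} = \{x_2,\epsilon_2/b\} = 0$ give
\begin{equation}\label{eq:good}
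\{x,b\} = \{x_0,b\} - \{x_1,\epsilon_1\} - \{x_2,\epsilon_2\},
\end{equation}
where a term with $\epsilon_i=0$ is left out. What matters is that
$x_0 \in R^* \cap (1+cR)$, $\epsilon_i \in cR$ and $x_i \in 1+\epsilon_iR'$.

Goodness is checked modulo each $M$, and it holds there if $x \equiv 1$ and
$b$ is not in $R/M$. Suppose that modulo $M$ we are allowed to multiply first
$x$ (unless it is already $1$), and then $b$, by arbitrary nonzero norms from
\'etale algebras of rank $p$ over $R'/MR'$. Then we can make the pair good
modulo $M$. If $R/M$ is finite this is because norms are surjective. If $R/M$
is infinite, view $R'/MR'$ as an affine space over $R/M$. Goodness is a
Zariski open condition, and the $p$th powers are dense since the extension is
separable. So we can move $x$ until it forms a good pair with some element,
and then move $b$ to be such an element.

\begin{lemma}\label{lem:smallnorm} If $R'/R$ is inert and $0 \neq e \in R$,
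then the norm maps $U_n(R',e)$ into $U_n(R,e)$.
\end{lemma}

\begin{proof} We induct on $n$, for all $e$ at once, the case $n=1$ being
clear. Let $\Gamma$ be the group of elements whose norm lies in $U_n(R,e)$. By
the projection formula, induction and Lemma~\ref{lem:unit}, we have
\begin{equation}\label{eq:gamma}
\{\epsilon\}U_{n-1}(R',e') \subset \Gamma
\quad\hbox{whenever } 0 \neq e' \in eR \hbox{ and } \epsilon \in R[1/e']^*.
\end{equation}

Let $\{x,b_2,\ldots,b_n\}$ be one of the generators of $U_n(R',e)$, and set
$c = \eta^pe$. We may multiply $x$ by the norm of any unit of
$R'[X]/(X^p-b_2)$ that is $1$ modulo $c$. If $c \in M$ then $x \equiv 1$
modulo $M$, and if $c \notin M$ then this algebra is \'etale modulo $M$. We
may then multiply $b_2$ by norms from the Galois extension attached to the new
$x$. Thus we can assume $(x,b_2)$ is good, and apply (\ref{eq:good}). Each
$\epsilon_i$ has the form $\eta^pe'$ with $e' \in eR$, so the corresponding
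term is $\pm\{e'\}\{x_i,b_3,\ldots,b_n\}$. It is in $\Gamma$ by
(\ref{eq:gamma}).

It remains to treat $\{x_0,b_2,\ldots,b_n\}$, where $x_0 \in R$. If $n=2$ its
norm is $\{x_0,N(b_2)\}$ and we are done. If $n \geq 3$, we multiply $b_2$ and
$b_3$ by norms from the Galois extension of $R'$ attached to $x_0$ so as to
make $(b_2,b_3)$ good. Now (\ref{eq:good}), with $c=1$, reads
$$\{b_2,b_3\} = \{y_0,b_3\}-\{y_1,\delta_1\}-\{y_2,\delta_2\},$$
where $y_0 \in R^*$, $\delta_i \in R$ and $y_i \in 1+\delta_iR'$. The first
term contributes an element of $\{y_0\}U_{n-1}(R',e)$. By
Lemma~\ref{lem:product} we have $\{x_0,y_i\} \in U_2(R',e\delta_i)$, so the
other terms contribute elements of $\{\delta_i\}U_{n-1}(R',e\delta_i)$. All of
these are in $\Gamma$ by (\ref{eq:gamma}).
\end{proof}

\section{Smooth rings}\label{sec:two}

We call $R$ {\it smooth} if it is a domain obtained by localizing a smooth
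$\Lambda$ algebra at a finite set of primes. Throughout this section $R$ is
smooth, with field of fractions $K$. For a height one prime $Q$, let $O_Q$ be
the henselization of $R_Q$ and $K_Q$ its field of fractions. We say
$\alpha \in k_n(K)$ is {\it unramified} if its image in $k_n(K_Q)$ lies in
$U_n(O_Q)$ for every $Q$. This implies that all residues of $\alpha$ are zero,
but it says more when $p \in Q$. Our goal is:

\begin{theorem}\label{thm:purity} If $R$ is smooth, every unramified element
of $k_n(K)$ lies in $U_n(R)$.
\end{theorem}

Let $d=3$ if $p=2$, and $d=2$ otherwise. The residue fields of $R$ are
finitely generated, so each has a separable extension of degree $d$. Choose a
monic polynomial of degree $d$ which is irreducible and separable modulo every
maximal ideal. It defines a connected regular ring $R_1$, which is an inert
extension of $R$ and is again smooth. Repeat this to get a tower
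$R \subset R_1 \subset R_2 \subset \cdots$. The union $R_\infty$ is a
semilocal domain with infinite residue fields. If the image of
$\alpha \in k_n(K)$ lies in $U_n(R_\infty)$, then it lies in some $U_n(R_i)$,
and so $d^i\alpha \in U_n(R)$ by Lemma~\ref{lem:smallnorm}. As $d$ is prime to
$p$, it is enough to put $\alpha$ in $U_n(R_\infty)$.

Call a height one prime {\it vertical} if it contains a nonzero integer. There
are only finitely many of these. Let $D$ be the localization of $R$ at this
finite set, so $D$ is a semilocal principal ideal domain ($D=K$ if the set is
empty). It is the union of the rings $R[1/f]$ for $f \in R \cap D^*$.

\begin{lemma}\label{lem:dedekind} An unramified $\alpha$ lies in $U_n(D)$.
\end{lemma}

\begin{proof} Since $U_n(K) = k_n(K)$ we may assume $D \neq K$. Let $\pi$
generate the radical of $D$, and let $Q$ run over the vertical primes. By
Hensel's lemma for $Z^p+g(Z)-\pi a$, the group $1+\eta^p\pi O_Q$ consists of
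$p$th powers. So weak approximation gives
$$K^*/K^{*p}(1+\eta^p\pi D) \cong \bigoplus_Q k_1(K_Q).$$
We claim that in the same way
$$k_n(K)/\{1+\eta^p\pi D\}k_{n-1}(K) \cong \bigoplus_Q k_n(K_Q).$$
The left side is the $n$th tensor power of $\bigoplus_Q k_1(K_Q)$ modulo the
relations $x \otimes (1-x)$, in adjacent positions, for $x \in K-\{0,1\}$. By
approximation, the classes of $x$ and $1-x$ at each $Q$ can be taken,
independently, to be those of $x_Q$ and $1-x_Q$ for any
$x_Q \in K_Q-\{0,1\}$. Taking $x_Q$ near $0$ or near $1$ gives the pairs
$(\gamma,0)$ and $(0,\gamma)$ for any $\gamma \in k_1(K_Q)$. Thus the
relations include $k_1(K_Q) \otimes k_1(K_{Q'})$ for $Q \neq Q'$ and the
Steinberg relations of each $K_Q$, proving the claim.

Approximation also shows that $U_n(D)$ maps onto $\bigoplus_Q U_n(O_Q)$. So we
may assume $\alpha \in \{1+\eta^p\pi D\}k_{n-1}(K)$. Since $K = D[1/\pi]$,
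this group lies in $U_n(D,\pi)$ by Lemma~\ref{lem:unit}.
\end{proof}

Thus $\alpha \in U_n(R[1/f])$ for some $f \in R \cap D^*$. To remove $f$ we
pull $\alpha$ back to a curve over $R$ which agrees with the affine line along
the zeros of $f$. Let $B_0$ be the localization of $R[t]$ at all polynomials
with unit constant term. It is semilocal, $t$ is in its radical, and
$B_0/tB_0 = R$.

\begin{proposition}\label{prop:curve} Let $f \in R \cap D^*$. There is a
regular semilocal domain $B \supset B_0$, an element $h \in tB_0$, and a flat
homomorphism of $\Lambda$ algebras $\phi: R \to B$ with the following
properties.

a) $B$ is a localization of an \'etale $B_0$ algebra, $t$ is in the radical of
$B$, and $B/hB = B_0/hB_0$. In particular $B/B_0$ is faithfully flat.

b) In $B_0$, the element $h$ divides a monic polynomial in $t$.

c) $\phi(f)$ divides $h$, and the composition of $\phi$ with $B \to B/tB = R$
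is the identity.
\end{proposition}

\begin{proof} Let $V$ be the localization of $\Lambda$ at the elements that
are units in $R$. It is a field or a semilocal principal ideal domain. Since
$R$ is semilocal, we can choose $x_1,\ldots,x_m \in R$ whose differentials are
a basis of $\Omega_{R/V}$. Then $R$ is a localization of an \'etale algebra
$A$ over $V[x] = V[x_1,\ldots,x_m]$. After we invert all primitive polynomials
of $V[x]$, the only nonzero primes of $R$ that can remain are vertical. Thus
$f$ divides a primitive $\Phi \in V[x]$.

Take $l > \max(1,\deg\Phi)$ and define $\psi: V[x] \to R[s]$ by
$\psi(x_i) = x_i+s^{l^i}$. This is flat, because it is the composition of
$V[x] \subset V[x,s]$, an automorphism, and $V[x,s] \subset R[s]$. The nonzero
coefficients of $\psi(\Phi)$ are those of $\Phi(x+y) \in R[y_1,\ldots,y_m]$,
so they generate the unit ideal of $R$.

Form $C = R[s] \otimes_{\psi} A$, which is \'etale over $R[s]$. Sending $s$ to
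$0$ and $A$ into $R$ defines $\varepsilon: C \to R$. Let $B$ be the
localization of $C$ at $\varepsilon^{-1}(R^*)$. The kernel of $B/sB \to R$ is
an idempotent ideal, since this map is a section of a localization of an
\'etale $R$ algebra. It lies in the radical, so it is zero. Thus $B/sB = R$
with $s$ in the radical. It follows that $B$ is semilocal and connected, and
being regular it is a domain. The map $A \to B$ extends to $\phi: R \to B$,
and $\varepsilon\phi$ is the identity. Since $B$ is flat over $V[x]$ through
$\psi$, and $A/V[x]$ is \'etale, $\phi$ is flat.

It remains to choose the coordinate $t$. Set $h_1 = s^2\psi(\Phi)$, a multiple
of $\phi(f)$. The ring $C/h_1C$ is quasi-finite over $R$. By Zariski's main
theorem its spectrum is open in $\Spec T$ for a finite $R$ subalgebra $T$. Let
$J$ be the kernel of $\varepsilon: T \to R$. The localization of $T$ at
$\varepsilon^{-1}(R^*)$ is $B/h_1B$, where $J$ is generated by $s$. So $J$ is
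locally principal, and since $T$ is semilocal, $J = t_0T$. Let $t \in sB$ lift
the image of $t_0$. Then $tB+s^2B = sB$, so $t$ is $s$ times a unit. Hence
$dt$ generates $\Omega_{B/R}$, and $B$ is a localization of an \'etale $R[t]$
algebra. It contains $B_0$ and is faithfully flat over it.

View $T$ as an $R[t]$ algebra using $t_0$. Since $T/t_0T = R$, Nakayama's
lemma shows that $B_0$ maps onto the finite $B_0$ algebra
$T \otimes_{R[t]} B_0$. In this localization of $T$ the element $t_0$ is in
the radical, so it is $B/h_1B$. Therefore $B_0/I \cong B/h_1B$ for an ideal
$I$, which contains a monic polynomial because $t_0$ is integral over $R$. The
map $B/IB \to B/h_1B$ is a section of a localization of an \'etale $B_0/I$
algebra, so as before $IB = h_1B$. By faithful flatness $I$ is invertible.
Hence $I = hB_0$, and this $h$ has all the required properties.
\end{proof}

The next result moves our symbols from the curve to the line.

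\begin{lemma}\label{lem:excision} Every element of $U_n(B[1/h])$ is the sum of
an element of $U_n(B,h)$ and the image of an element of $U_n(B_0[1/h])$.
\end{lemma}

\begin{proof} By a), $B[1/h] = B_0[1/h]+h^jB$ for every $j$. Consider a
generator $\{x,b_2,\ldots,b_n\}$. Applying this to $(x-1)/\eta^p$, we find
$x' \in 1+\eta^pB_0[1/h]$ with $x-x' \in \eta^ph^jB$. If $j$ is large then
$h^{j-1}/x \in B$, so $x = x'x''$ with $x'' \in 1+\eta^phB \subset B^*$. By
faithful flatness $x'$ is a unit of $B_0[1/h]$. Lemma~\ref{lem:unit} shows
that $\{x'',b_2,\ldots,b_n\} \in U_n(B,h)$.

Write $x' = 1+\eta^pa/h^m$ with $a \in B_0$. We may assume $a \neq 0$. The
same approximation gives $b_i = b_i'b_i''$ with $b_i' \in B_0[1/h]^*$ and
$b_i'' = 1+h^{m+1}y_i$, where $y_i \in B$. By (\ref{eq:product}),
$$\{x',b_i''\} = \{1-\eta^pahy_i,\ au_i\}$$
with $u_i \in B[1/h]^*$. This is in $U_2(B,ah) \subset U_2(B,h)$ by
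Lemma~\ref{lem:unit}. Using that lemma once more, every term in the expansion
of $\{x',b_2'b_2'',\ldots,b_n'b_n''\}$ lies in $U_n(B,h)$, except perhaps
$\{x',b_2',\ldots,b_n'\}$. That term comes from $U_n(B_0[1/h])$.
\end{proof}

On the line it is convenient to use the coordinate $z = 1/t$. For $G \in R[z]$
monic and divisible by $z$, let $W_G \subset \PP^1_R$ be the complement of the
zeros of $G$. Then $\Spec B_0$ is the intersection of the $W_G$. The monic
polynomial in b) is $F(z)$ divided by a power of $z$, where $F(0)=1$. So
$B_0[1/h]$ is contained in the union of the rings $R[z][1/GF]$.

Given such a $G$, of degree $m$, we can find over $R_\infty$ a unit $r$ and
monic polynomials $P_0$, $P_1$ such that
\begin{equation}\label{eq:pencil}
\deg P_1 = m-1,\qquad P_0 = G-rP_1,\qquad
P_0P_1 \hbox{ is comaximal with } GF.
\end{equation}
Indeed, take $P_1 = (z-r_1)^{m-1}$ where $G(r_1)F(r_1)$ is a unit. Modulo a
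maximal ideal, $G-rP_1$ then shares a root with $GF$ for only finitely many
$r$, and the residue fields are infinite.

\begin{proof}[Proof of Theorem~\ref{thm:purity}] Let $\alpha$ be unramified.
Choose $f$ by Lemma~\ref{lem:dedekind} and apply
Proposition~\ref{prop:curve}. Then $\phi(\alpha) \in U_n(B[1/h])$, so
$\phi(\alpha) = \beta+\beta'$ where $\beta' \in U_n(B,h)$ and
$\beta \in U_n(B_0[1/h]) \subset k_n(K(z))$.

Since $\phi$ is flat, a height one prime of $B$ lies over a prime of height at
most one. Thus $\phi(\alpha)$ has zero residue at every height one prime of
$B$, and of course so does $\beta'$. By a), the primes dividing $h$ have the
same uniformizers and residue fields in $B_0$ as in $B$. It follows that
$\beta$ has zero residue at every height one prime of $B_0$. At $t=0$ the
value of $\phi(\alpha)$ is $\alpha$ by c), and the value of $\beta'$ is $0$
because $t$ divides $h$. That is, $\beta$ has value $\alpha$ at $z=\infty$.

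Choose $G$ such that $\beta \in U_n(R[z][1/GF])$ and the finitely many nonzero
residues of $\beta$ on $\PP^1_K$ occur at zeros of $G$. Extend scalars to
$R_\infty$ and choose $P_0,P_1,r$ as in (\ref{eq:pencil}). The function
$w = -P_0/(rP_1)$ has value $1$ at the zeros of $G$, so $\{w\}\beta$ has zero
residue there. Also $w$ has a simple pole at infinity. Weil reciprocity for
$\{w\}\beta$ therefore reads
$$\alpha = N_{P_0}\beta - N_{P_1}\beta.$$
This lies in $U_n(R_\infty)$ by Lemma~\ref{lem:bignorm}, which we saw is enough.
\end{proof}

\section{Cyclic algebras}\label{sec:three}

Let $R$ be any $\Lambda$ algebra. If $1+\eta^pa$ is a unit, the extension
$S_a$ has a class in $H^1(R,\Z/p)$. A unit $b$ has a Kummer class in
$H^1(R,\Z/p(1))$. We write
$$(a;b_2,\ldots,b_n) \in H^n_p(R)$$
for the cup product of the classes of $S_a,b_2,\ldots,b_n$, and call this a
{\it symbol}. Over a field $K$ of characteristic zero we identify $H^n_p(K)$
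with $k_n(K)$ by (A2), and the symbol becomes $\{1+\eta^pa,b_2,\ldots,b_n\}$.

To apply section two we must know that nothing is lost in passing to the field
of fractions. For local rings, results of this kind are in \cite{Sk}. The
curve we have already built gives the semilocal case.

\begin{proposition}\label{prop:inject} If $R$ is smooth then
$H^n_p(R) \to H^n_p(K)$ is injective.
\end{proposition}

\begin{proof} For a $\Lambda$ algebra or scheme $X$ write
$E(X) = H^n(X[1/p],\Z/p)$. We first show that $H^n_p(R) \to E(R)$ is
injective. By (A4), an element $\xi$ of the kernel comes from a logarithmic
form $\omega$ of degree $n-2$ over $\bar R = R/\eta R$. Let $\F$ be the union
of the extensions of $\F_p$ of degree $d^i$. The ring $\bar R \otimes \F$ is
semilocal, because the residue fields of $\bar R$ are finitely generated. So
by (A5) there is a subfield $\F' \subset \F$, of some degree $d^i$, such that
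on each component of $\bar R \otimes \F'$ the form $\omega$ is a sum of forms
$\dlog b_3 \wedge \cdots \wedge \dlog b_n$ with the $b_j$ units.

Choose a monic polynomial over $R$ which defines $\F'$ modulo $\eta$ and is
separable modulo every maximal ideal. It defines a finite \'etale $R'/R$ with
$R'/\eta R' = \bar R \otimes \F'$. As $R'$ is regular and semilocal, each
component of $R'/\eta R'$ has the form $R'/\pi R'$, and its units lift to
units of $R'$. Thus over $R'$ the form $\omega$ is the residue of a sum of
classes $\{\pi,b_3,\ldots,b_n\}$. By (A4), $\xi$ dies in $R'$. Taking the
trace gives $d^i\xi=0$, so $\xi=0$.

Now suppose $\xi \in E(R)$ dies in $K$. By (A2) and approximation, the residue
map from $H^{n-1}(K,\Z/p)$ to the sum of the groups $H^{n-2}(\kappa,\Z/p)$,
over the residue fields $\kappa$ at the nonzero primes of $D[1/p]$, is
surjective. So $E(D) \to E(K)$ is injective by the Gysin sequence, and $\xi$
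dies in $R[1/f]$ for some $f \in R \cap D^*$. Apply
Proposition~\ref{prop:curve}. Then $\phi(\xi) \in E(B)$ dies in $B[1/h]$. By
excision it is the image of some $\beta \in E(B_0)$ that dies in $B_0[1/h]$.
For a suitable $G$, the class $\beta$ is defined on $W_G$, dies in
$R[z][1/GF]$, and restricts to $\xi$ at $z=\infty$.

Extend scalars to $R_\infty$ and use (\ref{eq:pencil}). The function $G/P_1$
is a finite locally free map from $W_G$ to $\PP^1-\{0\}$, which is an affine
line. By (A6) the trace of $\beta$ under this map has the same restriction at
$r$ as at $\infty$. The fiber over $r$ is defined by $P_0$, and $\beta$
vanishes on it. The fiber over $\infty$ is the disjoint union of the section
$z=\infty$ and the subscheme defined by $P_1$, and $\beta$ vanishes on the
latter. Thus $\xi$ dies in $R_\infty$, and hence in some $R_i$. Again
$d^i\xi=0$, so $\xi=0$.
\end{proof}

Suppose $R$ is smooth and $Q$ has height one. Symbols generate $H^n_p$ of the
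residue field of $O_Q$ by (A2), and they lift to $O_Q$. By (A3) they generate
$H^n_p(O_Q)$. So every element of $H^n_p(R)$ has unramified image in $k_n(K)$.
Theorem~\ref{thm:purity} and Proposition~\ref{prop:inject} now give
\begin{equation}\label{eq:smooth}
H^n_p(R) \cong U_n(R) \qquad\hbox{for $R$ smooth.}
\end{equation}
To reach other rings we use Hoobler's device.

\begin{lemma}\label{lem:hoobler} Every semilocal $\Lambda$ algebra $R$ has the
form $\tilde R/J$, where $(\tilde R,J)$ is a henselian pair and $\tilde R$ is
a filtered direct limit of finite products of smooth rings.
\end{lemma}

\begin{proof} Map a polynomial ring over $\Lambda$ onto $R$, and let
$\tilde R$ be its henselization along the kernel. Then $\tilde R$ is a
filtered direct limit of smooth $\Lambda$ algebras, and it is semilocal
because $J$ is in its radical. Localize each of these algebras at the
preimages of the maximal ideals of $\tilde R$. This does not change the limit.
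\end{proof}

By (\ref{eq:smooth}) and (A1), symbols generate $H^n_p(\tilde R)$, and this
group is $H^n_p(R)$ by (A3). We have proved:

\begin{theorem}\label{thm:symbols} Let $R$ be any semilocal $\Z[\rho]$
algebra and $n \geq 1$. Then $H^n(R,\Z/p(n-1))$ is generated by the symbols
$(a;b_2,\ldots,b_n)$.
\end{theorem}

By a cyclic algebra over $R$ we mean the Azumaya algebra
$\Delta(S/R,\sigma,b)$ defined by a cyclic Galois extension $S/R$, a generator
$\sigma$ of its group, and a unit $b$.

\begin{corollary}\label{cor:ms} Let $\zeta$ be a primitive $m$th root of one
and let $R$ be any semilocal $\Z[\zeta]$ algebra. Then the $m$ torsion of
$\Br(R)$ is generated by cyclic algebras of degree dividing $m$.
\end{corollary}

\begin{proof} We may assume $m = p^r$ and $\rho = \zeta^{p^{r-1}}$. By (A1),
$H^2_p(R)$ maps onto the $p$ torsion of $H^2(R,{\mathbb G}_m)$, and $(a;b)$
maps, up to sign, to the class of $\Delta(S_a/R,\sigma,b)$. This settles
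$r=1$. If $p^r\gamma=0$, write $p^{r-1}\gamma$ as a sum of such classes.
Suppose each $S_a$ extends to a cyclic extension of degree $p^r$. Then
$\gamma$ differs from a sum of cyclic classes of degree $p^r$ by an element
killed by $p^{r-1}$, and we are done by induction.

Extending $S_a$ belongs to the theory of Sekiguchi and Suwa (see also
\cite{Sa2}), but a direct argument is short. We may assume $a$ is an
indeterminate and $R$ is a localization of $\Z[\zeta][a]$ at finitely many
primes. Set $x = 1+\eta^pa$. If $p \in R^*$, take the Kummer extension of
degree $p^r$ defined by $x$. Otherwise let $\hat R$ be the $p$-adic
completion, which is a regular semilocal domain. By Artin-Schreier-Witt theory
$S_a$ extends modulo $\zeta-1$, and hence over $\hat R$. Generically the
extension is the Kummer extension defined by some $y$. Since it is \'etale and
$\hat R$ is factorial, we can take $y$ to be a unit. Then $y = xw^p$ with
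$w \in \hat R^*$. Choose $w' \in R^*$ so close to $w$ that $w'/w$ is a $p^r$th
power in $\hat R$. The Kummer extension defined by $xw'^p$ is unramified at
every height one prime of $R$. By purity of the branch locus it comes from a
Galois extension of $R$, and this extends $S_a$.
\end{proof}

\section{Doing without $1/2$}\label{sec:four}

Now let $p=2$. Then $\Lambda = \Z$, so the last section applies to all
semilocal rings. We have $\eta^2=4$ and $S_a = R[Z]/(Z^2-Z-a)$. The norm form
of $S_a$ is
$$\nu_a = X^2+XY-aY^2, \qquad 1+4a \in R^*.$$

By a quadratic space we mean a finitely generated projective module of even
rank with a quadratic form whose polar form is nonsingular. Let $I_q(R)$ be
the Witt group of these spaces modulo hyperbolic ones. If $R$ is semilocal,
every space of constant rank is an orthogonal sum of binary spaces $u\nu_a$
with $u \in R^*$ (\cite[chapter I]{Ba}). For $n \geq 1$ let $I^n_q(R)$ be the
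subgroup generated by the scaled Pfister forms
\begin{equation}\label{eq:pfister}
u\,\langle 1,-b_2\rangle \otimes \cdots \otimes \langle 1,-b_n\rangle
\otimes \nu_a, \qquad u,b_i \in R^*.
\end{equation}
This is the usual filtration of $I_q(R) = I^1_q(R)$ by powers of the
fundamental ideal. Over a field $K$ of characteristic not two we have
$\nu_a \cong \langle 1,-(1+4a)\rangle$, so $I^n_q(K)$ is Milnor's $I^n$.

\begin{theorem}\label{thm:milnor} Let $R$ be any semilocal ring and
$n \geq 1$. There is an isomorphism
$$e_n: I^n_q(R)/I^{n+1}_q(R) \cong H^n(R,\Z/2(n-1))$$
which sends the form (\ref{eq:pfister}) to the symbol $(a;b_2,\ldots,b_n)$.
\end{theorem}

For fields this is (A2). Suppose $(\tilde R,J)$ is a henselian pair with
$\tilde R$ semilocal. The forms (\ref{eq:pfister}) lift from $\tilde R/J$ to
$\tilde R$. So do isometries, because the scheme of isometries between two
spaces is smooth and affine. Thus for all $n$,
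\begin{equation}\label{eq:rigid}
I^n_q(\tilde R) \cong I^n_q(\tilde R/J).
\end{equation}
The statement of the theorem passes to finite products and filtered direct
limits. By (\ref{eq:rigid}), (A3) and Lemma~\ref{lem:hoobler}, we may
therefore assume $R$ is smooth. In this case $I_q(R) \subset I_q(K)$ by (A7),
and we set
$$J^n = I_q(R) \cap I^n_q(K).$$
Clearly $I^n_q(R) \subset J^n$. The next two lemmas will show that equality
holds.

\begin{lemma}\label{lem:step} $J^n = I^n_q(R)+J^{n+1}$.
\end{lemma}

\begin{proof} Let $q \in J^n$, let $Q$ be a height one prime, and let $\kappa$
be the residue field of $O_Q$. We claim the image of $q$ lies in $I^n_q(O_Q)$.
Suppose it lies in $I^m_q(O_Q)$ with $m<n$. Write it as a sum of forms
(\ref{eq:pfister}), and let $\xi \in H^m_2(O_Q)$ be the corresponding sum of
symbols. The image of $\xi$ over $K_Q$ is $e_m(q)$, which is zero. Since $O_Q$
is a direct limit of smooth discrete valuation rings,
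Proposition~\ref{prop:inject} shows that $\xi=0$. Then $e_m(q)=0$ over
$\kappa$ as well, so $q$ maps into $I^{m+1}_q(\kappa)$. By (\ref{eq:rigid}) it
maps into $I^{m+1}_q(O_Q)$, and the claim follows.

The claim shows that $e_n(q) \in k_n(K)$ is unramified. By
Theorem~\ref{thm:purity} it equals $e_n(q')$ for some $q' \in I^n_q(R)$, and
then $q-q' \in J^{n+1}$.
\end{proof}

If $K$ has no orderings then $J^m=0$ for large $m$. In general we must also
deal with signatures.

\begin{lemma}\label{lem:real} $J^m = I^m_q(R)$ for all large $m$.
\end{lemma}

\begin{proof} By (A8), for large $m$ the group $I^m_q(K)$ is torsion free and
every basic open set of the real spectrum $\Sper R$ is defined by $m-1$ strict
inequalities. Let $q = \sum_i u_i\nu_{a_i} \in J^m$. Partition $\Sper R$
according to the signs of the units $u_i$ and $1+4a_i$. Each piece $W$ has the
form $\{b_1>0,\ldots,b_l>0\}$ with the $b_i$ units. On the orderings of $K$
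that lie in $W$, the signature of $q$ is a constant multiple of $2^m$.

Write $W = \{c_2>0,\ldots,c_m>0\}$ with $c_j \in R$. We want the $c_j$ to be
units. Since $c_j$ is positive on $W = \{b_1 \geq 0,\ldots,b_l \geq 0\}$, the
Positivstellensatz gives $t_j \in R$ with $t_jc_j \geq 1$ on $W$. For a
positive integer $k$ set
$$c_j' = k(1+t_j^2)c_j-1.$$
This is positive on $W$ and negative wherever $c_j \leq 0$, so the $c_j'$ also
define $W$. Take $k$ divisible by the characteristic of $R/M$ for each maximal
ideal $M$ where that is positive. If we avoid finitely many values of $k$ on
account of the other maximal ideals, then all the $c_j'$ and $1-4k$ are units.
The form
$$q_W = \langle 1,c_2'\rangle \otimes \cdots \otimes \langle 1,c_m'\rangle
\otimes \nu_{-k} \in I^m_q(R)$$
has signature $2^m$ on $W$ and $0$ elsewhere. Thus some integer combination
$q'$ of the $q_W$ has the same signature as $q$ at every ordering of $K$. By
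Pfister's local global principle, $q-q'$ is a torsion element of $I^m_q(K)$.
Hence $q=q'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:milnor}] For large $m$ the two lemmas
give $J^n = I^n_q(R)+J^m = I^n_q(R)$. The map $e_n$ of the field $K$ takes
$I^n_q(R)$ onto $U_n(R)$, which is $H^n_2(R)$ by (\ref{eq:smooth}), and it
takes the forms (\ref{eq:pfister}) to the stated symbols. Its kernel on
$I^n_q(R)$ is $J^{n+1} = I^{n+1}_q(R)$.
\end{proof}

When $n=2$ we obtain Merkurjev's theorem for all semilocal rings. Namely,
$I^2_q(R)/I^3_q(R)$ is the $2$ torsion of $\Br(R)$, and that group is
generated by quaternion algebras. We end by noting that the invariants $e_n$
see all of the Witt group.

\begin{corollary}\label{cor:classify} Let $q$ be a quadratic space of constant
rank less than $2^n$ over a semilocal ring $R$. If the successive invariants
$e_1(q),\ldots,e_{n-1}(q)$ vanish, then $q$ is zero in $I_q(R)$.
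\end{corollary}

\begin{proof} By Theorem~\ref{thm:milnor} we have $q \in I^n_q(R)$. Being a
sum of binary spaces, $q$ lifts to a space of the same rank over the ring
$\tilde R$ of Lemma~\ref{lem:hoobler}. By (\ref{eq:rigid}) and a limit
argument we may assume $R$ is smooth. Then $q$ is hyperbolic over $K$ by the
Arason-Pfister theorem, and (A7) finishes the proof.
\end{proof}

\appendix

\section*{Appendix}

Here are the results quoted in the text. All cohomology is \'etale
(hyper)cohomology.

\medskip\noindent
{\bf (A1)} (\cite[section 8]{BL}, summarized in \cite[section 1]{BM}.) On
every scheme there are complexes $\Z/p(n)$ of \'etale sheaves, with products
and pullbacks, whose cohomology commutes with filtered direct limits of rings.
The complex $\Z/p(0)$ is $\Z/p$, and $\Z/p(1)$ is the fiber of
$p: {\mathbb G}_m \to {\mathbb G}_m$. Where $p$ is invertible,
$\Z/p(n) = \mu_p^{\otimes n}$. On a regular scheme over $\F_p$,
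$\Z/p(n) = \Omega^n_{\log}[-n]$. Over $\Lambda[1/p]$ we use $\rho$ to identify
$\mu_p$ with $\Z/p$.

\medskip\noindent
{\bf (A2)} Let $F$ be a field that is a $\Lambda$ algebra. If $p \neq 0$ in
$F$, the norm residue map $k_n(F) \to H^n(F,\Z/p)$ is an isomorphism
(Voevodsky and Rost, \cite{Vo}). If $p=0$ in $F$, then $H^n_p(F)$ is a
quotient of $\Omega^{n-1}_F$, and the symbols are, up to sign, the classes of
the forms $a\dlog b_2 \wedge \cdots \wedge \dlog b_n$. In either case symbols
generate $H^n_p(F)$. Theorem~\ref{thm:milnor} holds for fields, by \cite{OVV}
in characteristic not two and by \cite{Ka} in characteristic two.

\medskip\noindent
{\bf (A3)} If $(R,J)$ is a henselian pair, then $H^n_p(R) \cong H^n_p(R/J)$.
This follows from \cite[Theorem 5.2]{AMMN} and \cite{Ga}; see the proof of
\cite[Proposition 2.7]{Bo}.

\medskip\noindent
{\bf (A4)} (\cite[Theorem 1.8]{BM} with \cite[Theorem 1.4]{BK}.) Let $R$ be a
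localization of a smooth $\Lambda$ algebra and let $j$ be the inclusion of
$\Spec R[1/p]$. The cone of $\Z/p(m) \to Rj_*\mu_p^{\otimes m}$ has no
cohomology sheaves below degree $m$. In degree $m$ it has the sheaf
$\Omega^{m-1}_{\log}$ of $R/\eta R$, through the residue of symbols. Taking
$m=n-1$, we have an exact sequence
$$H^{n-1}(R[1/p],\Z/p) \to H^0(R/\eta R,\Omega^{n-2}_{\log}) \to
H^n_p(R) \to H^n(R[1/p],\Z/p),$$
compatible with \'etale extensions of $R$. The second term is zero if $n=1$.

\medskip\noindent
{\bf (A5)} (\cite{EM} with \cite{GeL}; see also \cite{Ke1}.) If $A$ is a
semilocal domain which is a localization of a smooth algebra over an infinite
perfect field of characteristic $p$, then $H^0(A,\Omega^m_{\log})$ is
generated by the forms $\dlog b_1 \wedge \cdots \wedge \dlog b_m$ with
$b_i \in A^*$.

\medskip\noindent
{\bf (A6)} (\cite[XV 2.2 and XVII 6.2.3]{SGA4}.) On schemes where $p$ is
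invertible, $H^n(X,\Z/p) \cong H^n({\mathbb A}^1_X,\Z/p)$. Finite locally free
maps have traces on these groups. The traces commute with base change, are
additive for disjoint unions, and are the identity for the identity map.

\medskip\noindent
{\bf (A7)} (\cite[Theorem 9.1]{Ce}.) Over a regular semilocal domain $R$ which
is flat over $\Z$ with geometrically regular fibers, a generically trivial
torsor under a quasi-split reductive group is trivial. It follows that
$I_q(R) \to I_q(K)$ is injective. Indeed, a space that is hyperbolic over $K$
defines a generically trivial torsor under the split orthogonal group. A
generic section gives a section of the associated $\Z/2$ torsor, which extends
over $R$ by normality. Its preimage is a generically trivial torsor under the
split special orthogonal group.

\medskip\noindent
{\bf (A8)} Let $K$ be a field of characteristic zero. A Witt class of even
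rank with all signatures zero is torsion (Pfister). A form of rank less than
$2^n$ with class in $I^n$ is hyperbolic (Arason-Pfister). If $K$ is finitely
generated, then $I^m$ is zero for $K(\sqrt{-1})$ when $m$ is large, by
\cite{OVV}, and hence is torsion free for $K$. For these facts see
\cite[sections 23, 31 and 35]{EKM}.

Let $R$ be a localization of a finitely generated ring. By the theorem of
Br\"ocker and Scheiderer, there is an $s$ such that every basic open set
$\{b_1>0,\ldots,b_l>0\}$ of $\Sper R$ can be defined by $s$ strict
inequalities. By the Positivstellensatz, if $c \in R$ is positive on
$W = \{b_1 \geq 0,\ldots,b_l \geq 0\}$, then $tc = 1+t'$ for some $t,t' \in R$
that are nonnegative on $W$. For these facts see \cite{Sch} and \cite{ABR}.

\end{document}
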